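\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[Weak gradients in simply connected spaces]{The $p$-Weak Gradient does not depend on $p$ in simply connected spaces of finite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a locally compact, locally path connected and semilocally simply connected metric space of locally finite Hausdorff $2$-measure, the $p$-weak gradient is the same for all $1\leq p\leq\infty$. It is a slope on a fixed $2$-rectifiable set, which carries the length of every curve, and is zero elsewhere. No doubling condition, Poincar\'e inequality or manifold structure is assumed. We also show that a complete, simply connected, Ahlfors $2$-regular space with a $2$-Poincar\'e inequality has a $1$-Poincar\'e inequality. For every $Q>2$, independence of $p$ fails for Hausdorff $Q$-measure, even on closed manifolds.
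\end{abstract}
\maketitle

\section{Introduction}

In a metric measure space the length of the gradient of a function $f$ is replaced by the $p$-weak gradient $|\nabla f|_p$, which controls $f$ along all curves outside a family of $p$-modulus zero \cite{HKST15}, \cite{AGS13}. Di Marino and Speight \cite{DS15} showed that this object can depend on $p$, even for a doubling weight on $\R^n$. It is therefore important to know which spaces have a single first order calculus, common to all exponents.

This is known for doubling spaces with a $1$-Poincar\'e inequality \cite{Che99}, for $\mathrm{RCD}$ spaces \cite{GH16}, for spaces with the bounded interpolation property \cite{GN22} and, for Lipschitz functions, in blow-ups of differentiability spaces \cite{Sch}. In each of these cases the hypothesis supplies families of curves whose density is controlled quantitatively. We show that, for Hausdorff measure in dimension two, a qualitative topological hypothesis is enough.

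Throughout the paper $(X,d)$ is a locally compact separable metric space. We call $X$ semilocally simply connected if it is locally path connected and each point has a neighborhood whose loops are contractible in $X$. Locally contractible spaces have this property, and so do simply connected Peano continua. We write $D^p(X)$ for the class of functions with a locally $p$-integrable $p$-upper gradient (Definition \ref{def:ug}) and
\[|\nabla f|(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)}\]
for the slope, which is zero at isolated points. A set is $2$-rectifiable if $\Ha^2$-almost all of it is covered by countably many Lipschitz images of subsets of $\R^2$.

\begin{theorem}\label{thm:main}
Let $X$ be semilocally simply connected and equipped with the measure $\Ha^2$, which we assume locally finite. Then there is a $2$-rectifiable Borel set $R\subset X$ such that:
\begin{itemize}
\item[(1)] Every rectifiable curve in $X$ has zero length in $X\setminus R$.
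\item[(2)] If $1\leq p\leq\infty$ and $f\in D^p(X)$ then $|\nabla f|_p=|\nabla f|_1$ almost everywhere. More precisely, $|\nabla f|_p=0$ almost everywhere outside $R$, and almost all of $R$ is covered by countably many disjoint compact sets $E_j\subset R$ on which $f$ is Lipschitz and $|\nabla f|_p=|\nabla (f|_{E_j})|$ almost everywhere.
\end{itemize}
\end{theorem}

The set $X\setminus R$ can have positive measure, since there are spheres of finite area which are not rectifiable \cite[Appendix A]{SW10}.

Sobolev spaces can depend on the exponent in a second way. In an example of Koskela \cite{AGS13}, a function has $q$-integrable $p$-weak gradient for some $q>p$ but is not a Sobolev function for the exponent $q$. The next two theorems raise the exponent of a Sobolev function and lower the exponent of a Poincar\'e inequality. We say $X$ has no local cut points if no connected open set is disconnected by removing a point.

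\begin{theorem}\label{thm:strong}
Let $X$ be as in Theorem \ref{thm:main}. Suppose that $X$ has no local cut points and that $\Ha^2(B(x,r))\leq C_0r^2$ for all balls. If $f\in D^1(X)$ is continuous and $|\nabla f|_1\in L^q_\loc(X)$ for some $1<q\leq\infty$, then $f\in D^q(X)$.
\end{theorem}

\begin{theorem}\label{thm:poincare}
Let $X$ be complete, simply connected and Ahlfors $2$-regular. Then the following are equivalent:
\begin{itemize}
\item[(1)] $X$ admits a weak $1$-Poincar\'e inequality.
\item[(2)] $X$ admits a weak $2$-Poincar\'e inequality.
\item[(3)] $X$ is linearly locally connected.
\end{itemize}
\end{theorem}

Simple connectivity is needed here, because there are Ahlfors $2$-regular carpets with a $p$-Poincar\'e inequality exactly for $p>1$ \cite{MTW13}. Two planes glued at a point show that the exponent $2$ in (2) cannot be increased.

Independence of $p$ also holds, for simpler reasons, for $\Ha^Q$ with $Q<2$ (Remark \ref{rem:low}). The following theorem shows that $Q=2$ is the exact threshold. Its case $n=Q$ gives closed $n$-manifolds of finite volume for every $n\geq3$.

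\begin{theorem}\label{thm:example}
Let $Q>2$ and $\alpha>0$ be real and let $n$ be an integer with $2\leq n\leq Q$. There are a subset $X$ of a Euclidean space, homeomorphic to $S^1\times S^{n-1}$ and with $\Ha^Q(X)<\infty$, a compact set $Z\subset X$ with $\Ha^Q(Z)>0$, and a Lipschitz function $f$ such that, in $(X,|\cdot|,\Ha^Q)$:
\begin{itemize}
\item If $1\leq p\leq 1+\alpha$ then $|\nabla f|_p=0$ almost everywhere on $Z$.
\item If $1+\alpha<p<\infty$ then $|\nabla f|_p>0$ almost everywhere on $Z$.
\end{itemize}
\end{theorem}

In Theorem \ref{thm:llc} we use a result of Basso, Marti and Wenger \cite{BMW} to recover independence of $p$ on manifolds of any dimension, provided they are linearly locally contractible.

We now fix the definitions. The measure on $X$ is always a locally finite Hausdorff measure, and $|A|$ is the outer Lebesgue measure of a Euclidean set $A$. A path is a continuous map from a compact interval to $X$, and a curve is a Lipschitz path. We put $\int_\gamma g=\int g(\gamma(s))|\dot\gamma|(s)\dd s$, where $|\dot\gamma|$ is the metric speed. The length of $\gamma$ in a Borel set $A$ is $\int_\gamma\chi_A$.

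\begin{definition}\label{def:ug}
Let $1\leq p\leq\infty$. A property holds for $p$-a.e.\ curve if there is a Borel function $\rho\colon X\to[0,\infty]$ in $L^p_\loc(X)$ such that it holds whenever $\int_\gamma\rho<\infty$. A Borel function $g\colon X\to[0,\infty]$ in $L^p_\loc(X)$ is a $p$-upper gradient of a Borel function $f\colon X\to\R$ if
\begin{equation}\label{eq:ug}
|f(\gamma(b))-f(\gamma(a))|\leq\int_\gamma g
\end{equation}
for $p$-a.e.\ curve $\gamma\colon[a,b]\to X$. If such a $g$ exists we write $f\in D^p(X)$. The $p$-weak gradient $|\nabla f|_p$ is the $p$-upper gradient which is smallest almost everywhere.
\end{definition}

For $p<\infty$ the exceptional families are those of $p$-modulus zero, and $|\nabla f|_p$ always exists \cite{HKST15}. For $p=\infty$ its existence will be part of what we prove. If $p\leq q$ then a $q$-upper gradient is a $p$-upper gradient, so $|\nabla f|_p\leq|\nabla f|_q$. Given a null set, $p$-a.e.\ curve has zero length in it. If $g$ is a $p$-upper gradient of $f$ then, applying \eqref{eq:ug} to subcurves, we see that for $p$-a.e.\ curve
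\begin{equation}\label{eq:ac}
f\circ\gamma\text{ is absolutely continuous and }|(f\circ\gamma)'|\leq (g\circ\gamma)|\dot\gamma|\text{ a.e.}
\end{equation}

The space $X$ is Ahlfors $2$-regular if $\Ha^2(B(x,r))$ is comparable to $r^2$ for $0<r<\operatorname{diam}X$. It admits a weak $p$-Poincar\'e inequality if there are $C,\lambda\geq1$ such that
\[\frac1{\Ha^2(B)}\int_B|f-f_B|\dd\Ha^2\leq Cr\left(\frac1{\Ha^2(\lambda B)}\int_{\lambda B}|\nabla f|^p\dd\Ha^2\right)^{1/p}\]
for all Lipschitz $f$ and all balls $B$ of radius $r$, where $f_B$ is the mean of $f$ on $B$. It is linearly locally connected if, for some $\lambda\geq1$, any two points in a ball $B(z,r)$ are joined by a path in $B(z,\lambda r)$ and any two points outside $B(z,r)$ are joined by a path outside $B(z,r/\lambda)$.

Theorem \ref{thm:main} has a geometric consequence. Suppose in addition that $X$ is complete, that $\Ha^2$ is doubling and that a weak $p$-Poincar\'e inequality holds for some $1<p<\infty$. Then $X$ is quasiconvex and $|\nabla f|_p=|\nabla f|$ for Lipschitz $f$ \cite{Che99}. The length distance from a point is Lipschitz and has slope at least $1$, so $X\setminus R$ is null. Hence \emph{every such space is $2$-rectifiable}. This includes the spaces satisfying the conditions of Theorem \ref{thm:poincare}. It should be compared with the rectifiability theorem of David and Kleiner \cite{DK}, where the blow-ups are topological planes and two independent Alberti representations are given.

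The closest earlier work concerns metric surfaces, for which uniformization theorems are available \cite{Raj17}, \cite{NR}. For surfaces, a form of Theorem \ref{thm:main}(1) based on uniformization appears in \cite[Section 3.3]{LS}. For linearly locally contractible Ahlfors regular manifolds the $1$-Poincar\'e inequality is due to Semmes \cite{Sem96}. Our spaces may branch on a dense set, and we use no parametrization. We do borrow several ideas from the theory of surfaces. Level curves of Lipschitz functions are used to test weak gradients in \cite{EIR}, the set $A_u$ below was introduced by Meier and Ntalampekos \cite{MN}, and the use of a maximal function in Theorem \ref{thm:strong} goes back to \cite{Raj17}. We apply Rainwater's lemma in the manner of \cite{AM16}. The step in which two transversal families of curves produce a rectifiable set is an elementary case of the principle proved by Bate and Weigt \cite{BW}.

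The idea of the proof of Theorem \ref{thm:main} is as follows. The level curves of a Lipschitz function $u$ have bounded density with respect to $\Ha^2$, so they are seen by every exponent. We need to find enough of them. Simple connectivity implies that, whenever a curve crosses a level of $u$ outside a fixed small set, the crossing point lies in a non trivial continuum in that level. Thus one curve through a point creates level continua for all functions which vary along it. A covering argument shows that these continua have positive length in any set which is relevant for curves. Applying the topological fact again, now to the level curves themselves, we obtain a bi-Lipschitz chart which is ruled by level curves in a dense set of directions. On such a chart the weak gradient can be computed.

\section{Curves cross level sets at non trivial components}

In this section $X$ is semilocally simply connected. We call an open set $U$ small if every loop in $U$ is contractible in $X$. For a continuous function $u\colon X\to\R$, let $A_u$ be the union of those components of the sets $\{u=t\}$, $t\in\R$, which have more than one point.

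We recall the boundary bumping theorem. If $K$ is closed and connected, $L$ is a compact set not containing $K$ and $x\in K\cap L$, then the component of $x$ in $K\cap L$ meets $\partial L$. Hence $x\in A_u$ if and only if $x$ lies in a non trivial continuum on which $u$ is constant. The union of all such continua which have diameter at least $1/k$ and lie in a fixed compact set is compact. Therefore $A_u$ is $\sigma$-compact.

The following local form of unicoherence is the only place where we use that loops are contractible.

\begin{lemma}\label{lem:separate}
Let $U$ be small, let $P\subset U$ be a continuum and let $u\colon X\to\R$ be continuous. Suppose $a,b\in P$ and $u(a)<t<u(b)$. Then $P$ meets a component of $\{u=t\}$ which either is not compact or meets every path from $a$ to $b$ in $U$.
\end{lemma}

\begin{proof}
Put $F=\{u=t\}$ and suppose the conclusion fails. Then each component of $F$ meeting $P$ is compact and is avoided by a path from $a$ to $b$ in $U$. A compact component of the locally compact space $F$ has arbitrarily small neighborhoods in $F$ which are compact and open. By compactness of $P\cap F$, and by taking differences, we can cover $P\cap F$ by disjoint compact relatively open sets $F_1,\dots,F_k\subset F$ such that $F_j$ is avoided by a path $\sigma_j$ from $a$ to $b$ in $U$.

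Choose open sets $V_j\supset F_j$ with disjoint compact closures such that $\overline{V_j}$ meets neither $F\setminus F_j$ nor $\sigma_j$. Let $V=\bigcup_jV_j$. The compact set $(P\setminus V)\cup\partial V$ contains $a,b$ and does not meet $F$, so $|u-t|>\varepsilon$ on it for some $\varepsilon>0$. The open set $U\cap(V\cup\{|u-t|>\varepsilon\})$ contains $P$, hence it contains a path $\sigma$ from $a$ to $b$.

Let $\psi\colon X\to[0,1]$ be continuous, equal to $0$ on $\{u\leq t-\varepsilon\}$ and equal to $1$ on $\{u\geq t+\varepsilon\}$. Define continuous maps $\theta_j\colon X\to S^1$ by $\theta_j=e^{2\pi i\psi}$ on $V_j$ and $\theta_j=1$ elsewhere. Along $\sigma$ we have $\theta_1\cdots\theta_k=e^{2\pi i\psi}$, so the winding numbers of the loops $\theta_j\circ\sigma$ add up to $1$. Choose $j$ for which this winding number is not zero. Since $\theta_j=1$ on $\sigma_j$, the loop formed by $\sigma$ and the reverse of $\sigma_j$ is not contractible in $X$. This contradicts the smallness of $U$.
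\end{proof}

A single point can meet every path between two others, as happens in a tree. The next lemma shows that such points may be ignored.

\begin{lemma}\label{lem:cross}
There is a set $N_0\subset X$, which is a countable union of images of curves, with the following property. If $u\colon X\to\R$ is continuous, $\gamma$ is a curve, $s$ is an interior point of its domain at which $u\circ\gamma$ has a non zero derivative, and $\gamma(s)\notin N_0$, then $\gamma(s)\in A_u$.
\end{lemma}

\begin{proof}
Choose a countable family which is uniformly dense among all curves $[0,1]\to X$, and let $N_0$ be the union of the images. Let $x=\gamma(s)$ be as in the statement, put $t=u(x)$ and let $U$ be a small neighborhood of $x$. For small $\delta>0$ the continuum $P=\gamma([s-\delta,s+\delta])$ lies in $U$ and meets $\{u=t\}$ only at $x$. Its end points can be labelled so that $u(a)<t<u(b)$.

Some curve of our family lies in $U$ and joins a path connected neighborhood of $a$ in $U\setminus\{x\}$ to such a neighborhood of $b$. It avoids $x$ because $x\notin N_0$. Hence there is a path from $a$ to $b$ in $U\setminus\{x\}$. By Lemma \ref{lem:separate}, the component of $x$ in $\{u=t\}$ is not $\{x\}$.
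\end{proof}

To turn continua into curves we use Eilenberg's inequality \cite[2.10.25]{Fed69}. For a Lipschitz map $u\colon X\to\R^{n-1}$ and a Borel function $h\geq0$, it states that
\begin{equation}\label{eq:eil}
\int^*_{\R^{n-1}}\int_{\{u=y\}}h\dd\Ha^1\dd y\leq C\operatorname{Lip}(u)^{n-1}\int_Xh\dd\Ha^n .
\end{equation}
We also use two facts about a continuum of finite $\Ha^1$ measure \cite[Section 4.4]{AT04}. Any two of its points are joined in it by an injective curve, and $\Ha^1$-almost all of it is covered by countably many injective curves lying in it.

\begin{lemma}\label{lem:level}
Suppose $\Ha^2$ is locally finite and $u\colon X\to\R$ is Lipschitz. For almost every $t$, $\Ha^1$-almost all of $A_u\cap\{u=t\}$ is covered by countably many injective curves lying in $\{u=t\}$.
\end{lemma}

\begin{proof}
Let $L_k$ be increasing compact sets whose interiors cover $X$. By \eqref{eq:eil}, for almost every $t$ all the sets $L_k\cap\{u=t\}$ have finite $\Ha^1$ measure. Each then has only countably many non trivial components, since these have positive measure. These components are continua of finite measure and together they cover $A_u\cap\{u=t\}$.
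\end{proof}

\section{Level sets of zero length are not seen by curves}

In this section we prove a converse to Eilenberg's inequality. No topological hypothesis is needed. We use Rainwater's lemma \cite[Lemma 9.4.3]{Rud80} in the following form. Let $\mathcal B$ be a weak$^*$ compact convex set of probability measures on a compact metric space. If a finite measure $\mu$ is singular to every member of $\mathcal B$, then $\mu$ is concentrated on a Borel set which is null for every member of $\mathcal B$.

\begin{proposition}\label{prop:null}
Suppose $\Ha^2$ is locally finite. Let $u\colon X\to\R$ be $1$-Lipschitz and let $K\subset X$ be compact, with $\Ha^1(K\cap\{u=t\})=0$ for almost every $t$. Then there is a Borel set $N$ with $\Ha^2(N)=0$ such that every curve $\gamma$ satisfies
\[(u\circ\gamma)'=0\quad\text{almost everywhere on }\gamma^{-1}(K\setminus N).\]
\end{proposition}

\begin{proof}
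Fix a compact neighborhood $L$ of $K$. For $k\in\mathbb N$, let $\mathcal P_k$ be the set of pairs $(\gamma,m)$ where $\gamma\colon[0,1]\to L$ is $k$-Lipschitz, $m$ is a probability measure on $[0,1]$ and $(u\circ\gamma)_\#m\leq k\Le^1$. This set is compact for uniform convergence of $\gamma$ and weak$^*$ convergence of $m$. Therefore the measures
\[\beta=\int_{\mathcal P_k}\gamma_\#m\dd\pi(\gamma,m),\]
where $\pi$ is a probability measure on $\mathcal P_k$, form a weak$^*$ compact convex set $\mathcal B_k$.

\smallskip
\textbf{Step 1.} Every $\beta\in\mathcal B_k$ is singular to $\Ha^2|_K$.

Let $\pi$ represent $\beta$ and define the finite measure $\Lambda=k\int\gamma_\#(\Le^1|_{[0,1]})\dd\pi$. For $(\gamma,m)\in\mathcal P_k$ the image of $u\circ\gamma$ has length at least $1/k$, so $\gamma$ has diameter at least $1/k$. If $r<1/(4k)$ and $\gamma$ meets $B(x,r)$, then $\gamma$ is not contained in $B(x,2r)$ and so spends time at least $r/k$ there. Thus the pairs for which $\gamma$ meets $B(x,r)$ have $\pi$ measure at most $\Lambda(B(x,2r))/r$. For every Borel set $I\subset\R$ this gives
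\[\beta\big(B(x,r)\cap u^{-1}(I)\big)\leq k|I|\,\Lambda(B(x,2r))/r.\]
Since $u_\#\beta\leq k\Le^1$, we may disintegrate $\beta=\int\beta_t\dd t$ with $\beta_t$ concentrated on $\{u=t\}$. For almost every $t$ we obtain
\begin{equation}\label{eq:slice}
\beta_t(B(x,r))\leq k\,\Lambda(B(x,2r))/r
\end{equation}
for all $x$ in a countable dense subset of $X$ and all rational $0<r<1/(4k)$.

Consider the closed sets
\[G_i=\{x\in K\colon\Lambda(B(x,r))\leq ir^2\text{ for all }0<r<1/i\}.\]
A finite measure has finite upper $2$-density at $\Ha^2$-almost every point, by the $5r$-covering lemma. Hence $\Ha^2|_K$ is concentrated on $\bigcup_iG_i$. Let $x\in G_i$ and let $r$ be small and rational. Applying \eqref{eq:slice} to a ball of radius $2r$ with center within distance $r$ of $x$, we get
\[\beta_t(B(x,r))\leq k\,\Lambda(B(x,5r))/(2r)\leq13\,kir.\]
By the definition of Hausdorff measure, $\beta_t(G_i)\leq13\,ki\,\Ha^1(G_i\cap\{u=t\})$, which is zero for almost every $t$. So $\beta(G_i)=0$ for every $i$.

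\smallskip
\textbf{Step 2.} Construction of $N$.

By Rainwater's lemma there are Borel sets $K_k\subset K$ with $\Ha^2(K\setminus K_k)=0$ and $\beta(K_k)=0$ for all $\beta\in\mathcal B_k$. Let $N=K\setminus\bigcap_kK_k$ and suppose the conclusion fails for a curve $\gamma$. After passing to a subcurve and reparametrizing, we may assume $\gamma\colon[0,1]\to L$. There is a compact set $S\subset\gamma^{-1}(K\setminus N)$ of positive measure on which $u\circ\gamma$ is bi-Lipschitz. Let $m$ be normalized Lebesgue measure on $S$. For large $k$ we have $(\gamma,m)\in\mathcal P_k$, so $\gamma_\#m\in\mathcal B_k$. This is impossible because $\gamma_\#m(K_k)=1$.
\end{proof}

\section{The $p$-weak gradient on ruled charts}

Throughout this section $n\geq2$ is an integer and $X$ carries the locally finite measure $\Ha^n$. We isolate a class of sets on which all exponents see every direction.

\begin{definition}\label{def:chart}
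A compact set $E\subset X$ is a ruled chart if there is a Lipschitz map $\Phi\colon X\to\R^n$, bi-Lipschitz on $E$, with the following property. For each $e\in\mathbb Q^n\setminus\{0\}$ and almost every line $\ell$ parallel to $e$, $\Ha^1$-almost all of $E\cap\Phi^{-1}(\ell)$ is covered by countably many injective curves lying in $\Phi^{-1}(\ell)$.
\end{definition}

The curves are allowed to leave $E$. A map defined on a subset of $\R^n$, or of a line, will be called countably Lipschitz if almost all of its domain is covered by countably many sets on which it is Lipschitz. A function of one variable which is differentiable almost everywhere has this property. We will also use the following consequence of \cite[3.2.2 and 3.2.3]{Fed69}:
\begin{itemize}
\item[$(*)$] If $\varphi$ is a real Lipschitz function on an interval, then the interval is the union of countably many compact sets on which $\varphi$ is bi-Lipschitz and a set whose image under $\varphi$ is null.
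\end{itemize}

The first lemma is a metric version of Stepanov's theorem on approximate partial derivatives \cite[3.1.4]{Fed69}. We include the short proof.

\begin{lemma}\label{lem:stepanov}
Let $A\subset\R^n$ be compact and let $\Psi$ be a Borel map from $A$ to a separable metric space. Suppose $\Psi$ is countably Lipschitz on $A\cap\ell$ for almost every line $\ell$ in each coordinate direction. Then almost all of $A$ is covered by countably many disjoint compact subsets on which $\Psi$ is Lipschitz.
\end{lemma}

\begin{proof}
By Lusin's theorem and exhaustion, it suffices to start from a compact set $A_0\subset A$ of positive measure on which $\Psi$ is continuous, and to find a compact subset of positive measure on which $\Psi$ is Lipschitz. We construct compact sets $A_0\supset A_1\supset\dots\supset A_n$ of positive measure and constants $L_k$ such that
\[d(\Psi(z),\Psi(z'))\leq L_k|z-z'|\quad\text{if }z,z'\in A_k\text{ and }z-z'\in\operatorname{span}(e_1,\dots,e_k).\]
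There is nothing to prove for $k=0$. Given $A_k$, put $e=e_{k+1}$ and
\[H_m(z)=\{h\in\R\colon z+he\in A_k,\ d(\Psi(z+he),\Psi(z))\leq m|h|\}.\]
Let $W_m$ be the set of $z\in A_k$ with $|[-r,r]\setminus H_m(z)|\leq r/4$ for all $0<r\leq1/m$. This set is compact, since $\{(z,h)\colon z\in A_k,\ h\in H_m(z)\}$ is compact. By the hypothesis, the one dimensional density theorem and Fubini's theorem, the sets $W_m$ cover almost all of $A_k$. Choose $m$ and a compact set $A_{k+1}\subset W_m$ of positive measure and diameter at most $1/m$.

Let $z,z'\in A_{k+1}$ with $z-z'\in\operatorname{span}(e_1,\dots,e_{k+1})$ and $r=|z-z'|>0$. The intervals of radius $r$ around $z_{k+1}$ and $z'_{k+1}$ overlap in length at least $r$. Hence there are $h\in H_m(z)$ and $h'\in H_m(z')$, both in $[-r,r]$, with $z_{k+1}+h=z'_{k+1}+h'$. The inductive hypothesis applies to $z+he$ and $z'+h'e$. It gives $d(\Psi(z),\Psi(z'))\leq(L_k+2m)r$, as required.
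\end{proof}

We now bound every $1$-upper gradient from below.

\begin{lemma}\label{lem:lower}
Let $E$ be a ruled chart and $f\in D^1(X)$. Then almost all of $E$ is covered by countably many compact subsets $E_j$ on which $f$ is Lipschitz and $|\nabla(f|_{E_j})|\leq|\nabla f|_1$ almost everywhere.
\end{lemma}

\begin{proof}
Put $g=|\nabla f|_1$, $A=\Phi(E)$, $\Psi=(\Phi|_E)^{-1}$ and $F=f\circ\Psi$. Choose $\rho\in L^1_\loc(X)$ such that \eqref{eq:ac} holds whenever $\int_\gamma\rho<\infty$.

Fix $e\in\mathbb Q^n\setminus\{0\}$. Apply \eqref{eq:eil} to the composition of $\Phi$ with the orthogonal projection onto $e^\perp$. For almost every line $\ell$ parallel to $e$, we find that $\rho$ is $\Ha^1$-integrable on compact subsets of $\Phi^{-1}(\ell)$. Thus \eqref{eq:ac} holds for every injective curve in $\Phi^{-1}(\ell)$.

Fix such a line for which Definition \ref{def:chart} also provides curves. Let $\gamma$ be one of them, parametrized by arc length, and put $\varphi=\Phi\circ\gamma$. By $(*)$ and \eqref{eq:ac}, apart from a set with null image under $\varphi$, the set $\gamma^{-1}(E)$ is a countable union of compact sets $S$ on which $\varphi$ is bi-Lipschitz and $f\circ\gamma$ is Lipschitz. As $\gamma$ and $S$ vary, the sets $\varphi(S)$ cover almost all of $A\cap\ell$. On $\varphi(S)$ we have $\Psi=\gamma\circ(\varphi|_S)^{-1}$. It follows that $F$ is countably Lipschitz on $A\cap\ell$. Moreover, at almost every point $z=\varphi(s)$ of $\varphi(S)$,
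\begin{equation}\label{eq:line}
\operatorname*{ap\,lim}_{z'\to z,\ z'\in\ell}\frac{|F(z')-F(z)|}{d(\Psi(z'),\Psi(z))}=|(f\circ\gamma)'(s)|\leq g(\Psi(z)).
\end{equation}

By Lemma \ref{lem:stepanov}, almost all of $A$ is covered by compact subsets $A_j$ on which $F$ is Lipschitz. Extend $F|_{A_j}$ to a Lipschitz function $F_j$ on $\R^n$. Embed $X$ isometrically in $\ell^\infty$ and extend $\Psi$ to a Lipschitz map $\R^n\to\ell^\infty$. By the theorems of Rademacher and Kirchheim \cite{Kir94}, at almost every $z\in A_j$ the function $F_j$ is differentiable and
\[d(\Psi(z+v),\Psi(z))=\|v\|_z+o(|v|)\]
for a seminorm $\|\cdot\|_z$. At density points of $A_j$ this is a norm, because $\Psi$ is bi-Lipschitz on $A$. By \eqref{eq:line} and Fubini's theorem, for almost every $z\in A_j$ we have
\[|DF_j(z)e|\leq g(\Psi(z))\,\|e\|_z\]
for all $e\in\mathbb Q^n$, and hence for all $e\in\R^n$. This says that the slope of $f$ restricted to $E_j=\Psi(A_j)$ is at most $g$ at $\Psi(z)$. Since $\Psi$ maps null sets to null sets, the lemma follows.
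\end{proof}

The matching upper bound holds as soon as the charts account for all curves.

\begin{proposition}\label{prop:charts}
Let $R\subset X$ be the union of countably many ruled charts and a Borel null set. If every curve has zero length in $X\setminus R$, then statement (2) of Theorem \ref{thm:main} holds in $(X,d,\Ha^n)$.
\end{proposition}

\begin{proof}
Let $f\in D^p(X)\subset D^1(X)$. Apply Lemma \ref{lem:lower} to each chart. Passing to a subset does not increase the slope, so we may take all the resulting compact sets $E_j$ to be disjoint. Define $G=|\nabla(f|_{E_j})|$ on $E_j$ and $G=0$ outside $\bigcup_jE_j$. For every $p$-upper gradient $g$ of $f$ we have
\[G\leq|\nabla f|_1\leq g\quad\text{almost everywhere}.\]
In particular $G\in L^p_\loc(X)$, and it remains to show that $G$ is a $p$-upper gradient.

For $p$-a.e.\ curve $\gamma$, parametrized by arc length, $f\circ\gamma$ is absolutely continuous and $\gamma$ has zero length outside $\bigcup_jE_j$. Almost every $s$ is then a non isolated point of one of the sets $\gamma^{-1}(E_j)$. Computing the derivative along that set gives $|(f\circ\gamma)'(s)|\leq G(\gamma(s))$. Integration gives \eqref{eq:ug}.
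\end{proof}

\section{Construction of the set $R$}

In this section $X$ satisfies the hypotheses of Theorem \ref{thm:main} and $n=2$. Since $\Ha^2$ is $\sigma$-finite, there is a countable union $R_0$ of ruled charts, possibly empty, which contains almost all of every ruled chart. We show that the level continua of a Lipschitz function have no length outside $R_0$.

\begin{lemma}\label{lem:outside}
Let $u\colon X\to\R$ be Lipschitz and let $K\subset A_u\setminus R_0$ be compact. Then $\Ha^1(K\cap\{u=t\})=0$ for almost every $t$.
\end{lemma}

\begin{proof}
Fix a dense sequence $(x_j)$ in $X$ and put $u_j=d(x_j,\cdot)$. By \cite[Section 4.1]{AT04}, every curve satisfies
\begin{equation}\label{eq:speed}
|\dot\gamma|=\sup_j|(u_j\circ\gamma)'|\quad\text{almost everywhere}.
\end{equation}
Suppose the lemma fails. The set $N_0$ of Lemma \ref{lem:cross} has $\sigma$-finite $\Ha^1$ measure, so $\Ha^1(N_0\cap\{u=t\})=0$ for all but countably many $t$. By Lemma \ref{lem:level} there is a set $T\subset\R$ with $|T|>0$ such that, for each $t\in T$, some curve $\gamma_t$ in $\{u=t\}$ has positive length in $K\setminus N_0$. By \eqref{eq:speed}, after shrinking $T$, there is a single function $v=u_j$ such that $(v\circ\gamma_t)'\neq0$ on a set $S_t\subset\gamma_t^{-1}(K\setminus N_0)$ of positive measure for all $t\in T$. We remove the end points of the domain from $S_t$.

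Define $\Phi=(u,v)\colon X\to\R^2$ and the Borel set
\[K'=K\cap\bigcap_{a\in\mathbb Q^2\setminus\{0\}}A_{a\cdot\Phi}.\]
We claim that $\gamma_t(S_t)\subset K'$. If $a_2=0$ then $A_{a\cdot\Phi}=A_u\supset K$. If $a_2\neq0$ then $(a\cdot\Phi\circ\gamma_t)'=a_2(v\circ\gamma_t)'\neq0$ on $S_t$, and Lemma \ref{lem:cross} applies. This proves the claim.

Thus $\Phi(K')$ contains $\{t\}\times v(\gamma_t(S_t))$, which has positive length, for each $t\in T$. The set $K'$ is the union of a $\sigma$-compact set and an $\Ha^2$ null set, so $\Phi(K')$ is measurable. By Fubini's theorem it has positive measure. Hence there is a compact set $K''\subset K'$ such that $A=\Phi(K'')$ has positive measure. A continuous map between compact metric spaces has a Borel right inverse on its image. Let $\Psi\colon A\to K''$ be such an inverse of $\Phi$.

Lines in a rational direction are the level sets of $z\mapsto a\cdot z$ for some $a\in\mathbb Q^2\setminus\{0\}$. Since $K''\subset A_{a\cdot\Phi}$, Lemma \ref{lem:level} gives the following for almost every such line $\ell$:
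\begin{equation}\label{eq:ruled}
\begin{gathered}
\Ha^1\text{-almost all of }K''\cap\Phi^{-1}(\ell)\text{ is covered by}\\
\text{countably many injective curves in }\Phi^{-1}(\ell).
\end{gathered}
\end{equation}
Apply $(*)$ to $\Phi\circ\gamma$ for each of these curves $\gamma$. At almost every point of $A\cap\ell$, the map $\Psi$ agrees with one of the countably many resulting Lipschitz maps $\gamma\circ(\Phi\circ\gamma|_S)^{-1}$. So $\Psi$ is countably Lipschitz on $A\cap\ell$.

By Lemma \ref{lem:stepanov}, $\Psi$ is Lipschitz on a compact set $A'\subset A$ of positive measure. Then $E=\Psi(A')$ is compact, $\Phi$ is bi-Lipschitz on $E$ and $\Ha^2(E)>0$. By \eqref{eq:ruled}, $E$ is a ruled chart. Since $E\cap R_0=\varnothing$, this contradicts the choice of $R_0$.
\end{proof}

We now combine this with Lemma \ref{lem:cross} and Proposition \ref{prop:null}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
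Let $u_j$ be as in \eqref{eq:speed}. For each $j$, write $A_{u_j}\setminus R_0$ as the union of countably many compact sets and a null set. By Lemma \ref{lem:outside}, Proposition \ref{prop:null} applies to each of these compact sets. We obtain Borel null sets $N_j$, $j\geq1$, such that every curve $\gamma$ has $(u_j\circ\gamma)'=0$ almost everywhere on $\gamma^{-1}(A_{u_j}\setminus(R_0\cup N_j))$. By Lemma \ref{lem:cross} the same is true on $\gamma^{-1}(X\setminus(A_{u_j}\cup N_0))$. Let
\[R=R_0\cup\bigcup_{j\geq0}N_j.\]
This set differs from $R_0$ by an $\Ha^2$ null set, so it is $2$-rectifiable. By \eqref{eq:speed}, every curve has zero speed almost everywhere on $\gamma^{-1}(X\setminus R)$. This proves (1), and (2) follows from Proposition \ref{prop:charts}.
\end{proof}

\begin{remark}\label{rem:low}
Suppose $X$ is semilocally simply connected and $\Ha^Q$ is locally finite for some $0<Q<2$. Then $\Ha^2(X)=0$, so $u_j(A_{u_j})$ is null by \eqref{eq:eil}. Hence $(u_j\circ\gamma)'=0$ almost everywhere on $\gamma^{-1}(A_{u_j})$, and by Lemma \ref{lem:cross} every curve has zero length outside $N_0$. If $Q>1$ then $N_0$ is null and all weak gradients vanish. If $Q<1$ then all curves are constant. If $Q=1$ then a locally integrable function is integrable along every injective curve, so a $1$-upper gradient satisfies \eqref{eq:ug} on all injective curves and therefore on all curves. In each case the weak gradient does not depend on $p$.
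\end{remark}

\section{Improving the exponent}

In this section we prove Theorems \ref{thm:strong} and \ref{thm:poincare}. In both proofs we estimate the oscillation of a function by counting the levels which contain a continuum of a definite size.

We start with the setting of Theorem \ref{thm:strong} and put $g=|\nabla f|_1$. Fix a ball $V=B(x_0,r_0)$ such that $B(x_0,4r_0)$ lies in a small connected open set $U$ with compact closure. Since $X$ has no local cut points, $U\setminus\{x\}$ is path connected for every $x$. Lemma \ref{lem:separate} therefore gives, for each continuous $u\colon X\to\R$ and each continuum $P\subset U$,
\begin{equation}\label{eq:meets}
P\cap A_u\cap\{u=t\}\neq\varnothing\quad\text{whenever}\quad\min_Pu<t<\max_Pu.
\end{equation}

\begin{lemma}\label{lem:count}
For $z\in V$ and $0<r<r_0$, let $T(z,r)$ be the set of $t$ for which $\{f=t\}$ contains a continuum meeting both $B(z,r)$ and $\{d(z,\cdot)>2r\}$. Then, with an absolute constant $C$,
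\[|T(z,r)|\leq\frac Cr\int_{B(z,2r)}g\dd\Ha^2.\]
\end{lemma}

\begin{proof}
Put $u=d(z,\cdot)$. If $t\in T(z,r)$ then, by boundary bumping, $\{f=t\}$ contains a continuum $P\subset\{u\leq2r\}$ which meets $B(z,r)$ and $\{u=2r\}$. By \eqref{eq:meets},
\[T(z,r)\subset f(A_u\cap\{u=s\})\quad\text{for all }r<s<2r.\]
Choose $\rho\in L^1_\loc(X)$ such that \eqref{eq:ug} holds whenever $\int_\gamma\rho<\infty$. By \eqref{eq:eil}, for almost every $s\in(r,2r)$ the function $1+\rho$ is $\Ha^1$-integrable on the compact set $\{u=s\}$. For such $s$, the set $A_u\cap\{u=s\}$ is a countable disjoint union of continua $\Gamma$ of finite $\Ha^1$ measure. Any two points of $\Gamma$ are joined by an injective curve in $\Gamma$, so $|f(\Gamma)|\leq\int_\Gamma g\dd\Ha^1$. Hence
\[|T(z,r)|\leq\int_{\{u=s\}}g\dd\Ha^1.\]
Averaging over $s$ and using \eqref{eq:eil} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
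Define
\[M(x)=\sup_{r>0}r^{-2}\int_{B(x,r)\cap U}g\dd\Ha^2.\]
By the upper bound on the measure of balls, this maximal operator is bounded on $L^\infty$. By the same bound and the $5r$-covering lemma it is of weak type $(1,1)$. Hence $M\in L^q(X)$. We show that \eqref{eq:ug} holds, with $9CM$ in place of $g$, for every curve in $V$. Summing these functions, each restricted to its own open set, over a locally finite cover of $X$ then gives a $q$-upper gradient of $f$.

Let $\gamma\colon[0,l]\to V$ be parametrized by arc length and let $J$ be the open interval between $f(\gamma(0))$ and $f(\gamma(l))$. For a large integer $k$ put $r=l/k$, $z_i=\gamma((i-\frac12)r)$ and $T_k=\bigcup_{i=1}^kT(z_i,r)$. For $(i-1)r\leq s\leq ir$ we have $B(z_i,2r)\subset B(\gamma(s),3r)$. So Lemma \ref{lem:count} gives
\[|T_k|\leq\sum_{i=1}^k9C\int_{(i-1)r}^{ir}M(\gamma(s))\dd s=9C\int_\gamma M.\]
If $t\in J$ then, by \eqref{eq:meets} applied to $f$, the curve $\gamma$ meets a non trivial continuum in $\{f=t\}$. Thus $t\in T_k$ for all large $k$. Outer measure is continuous along increasing unions, so $|J|\leq9C\int_\gamma M$.
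\end{proof}

For Theorem \ref{thm:poincare} we use that, when $n=2$, the right hand side of \eqref{eq:eil} can be replaced by $C\int_Xh|\nabla u|\dd\Ha^2$ (see \cite[Theorem 2.1]{MN}).

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
H\"older's inequality shows that (1) implies (2). That (2) implies (3) is known and does not use simple connectivity. Indeed, $X$ is then quasiconvex and satisfies the Poincar\'e inequality for all upper gradients \cite{Che99}, \cite{Kei03}. So it is a Loewner space, and Ahlfors regular Loewner spaces are linearly locally connected \cite[Theorems 5.7 and 3.13]{HK98}.

Suppose (3) holds with constant $\lambda$. Then $X$ is locally path connected, closed balls are compact, and $U=X$ is small. Let $f$ be Lipschitz and let $f(x)<t<f(y)$. Join $x$ to $y$ by a path in $B(x,2\lambda d(x,y))$. By Lemma \ref{lem:separate} this path meets, at some point $z$, a component $K$ of $\{f=t\}$ which is unbounded or meets every path from $x$ to $y$.

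Let $\delta=\min\{d(z,x),d(z,y)\}$. Some path from $x$ to $y$ avoids $B(z,\delta/\lambda)$, so $K$ is not contained in this ball. As $K$ is connected, $\Ha^1(K\cap B(z,\delta/\lambda))\geq\delta/\lambda$. The ball lies in $B_{xy}=B(x,4\lambda d(x,y))$, and on it the function
\[h_{xy}=\frac1{d(x,\cdot)}+\frac1{d(y,\cdot)}\]
is at least $1/(2\delta)$. Hence $\int_{\{f=t\}\cap B_{xy}}h_{xy}\dd\Ha^1\geq1/(2\lambda)$. Integrating in $t$, we obtain
\[|f(x)-f(y)|\leq C\lambda\int_{B_{xy}}h_{xy}|\nabla f|\dd\Ha^2.\]

Let $B$ be a ball of radius $r$. We may assume $r\leq2\operatorname{diam}X$. For $x,y\in B$ we have $B_{xy}\subset9\lambda B$. Ahlfors regularity gives $\int_Bd(x,z)^{-1}\dd\Ha^2(x)\leq Cr$ for every $z\in X$. Averaging the last inequality over $x,y\in B$, we get
\[\frac1{\Ha^2(B)}\int_B|f-f_B|\dd\Ha^2\leq\frac Cr\int_{9\lambda B}|\nabla f|\dd\Ha^2.\]
By Ahlfors regularity this is (1).
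\end{proof}

\section{The $p$-weak gradient depends on $p$ above dimension two}

In this section we prove Theorem \ref{thm:example}. We take a weight of the kind used in \cite{DS15} and realize it as the cross sectional measure of a bundle of curves $Z$. We then attach $Z$ to a manifold along very thin fingers, as in \cite[Appendix A]{SW10}. The fingers lie close to a two dimensional set, so for $Q>2$ their measure can be made too small to offer a way around the narrow parts of $Z$. We write $a\approx b$ when $a/b$ is bounded above and below by positive constants depending only on $Q$.

Let $\T=\R/2\pi\mathbb Z$, with distance written $|t-s|$, and let $(q_k)_{k\geq1}$ be dense in $\T$. Define the upper semicontinuous function
\[w(t)=\inf_k\min\{1,(4^k|t-q_k|)^\alpha\}.\]

\begin{lemma}\label{lem:weight}
If $p>1+\alpha$ then $w^{1/(1-p)}$ is integrable; in particular $w>0$ almost everywhere. If $p=1+\alpha$ then for each $j\in\mathbb N$ there is a bounded Borel function $g_j\geq0$ with $\int_\T g_j^pw\leq2^{-jp}$ and $\int_Ig_j\geq1$ for every arc $I$ of length $1/j$.
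\end{lemma}

\begin{proof}
If $s>0$ and $\alpha s<1$ then $\int_\T w^{-s}\leq2\pi+\sum_k2\cdot4^{-k}/(1-\alpha s)$, which gives the first assertion. For the second, put $\delta=1/(4j)$. Choose finitely many points $q_k$ such that every arc of length $1/j$ contains the $\delta$-neighborhood of one of them. For each chosen point consider the function
\[\frac{\chi_{\{\varepsilon<|t-q_k|<\delta\}}}{|t-q_k|\log(\delta/\varepsilon)}.\]
Its integral is $2$. The integral of its $p$-th power against $w$ is at most $2\cdot4^{k\alpha}\log(\delta/\varepsilon)^{1-p}$. Let $g_j$ be the maximum of these functions, with $\varepsilon$ sufficiently small.
\end{proof}

Let $D$ be the least integer greater than $Q-1$ and put $\tau=2^{-D/(Q-1)}<1/2$. Let $\Sigma$ be the space of sequences $\omega=(\omega_k)_{k\geq1}$ in the alphabet $\{-1,1\}^D$, with the uniform product measure $\nu$. Put
\[\lambda=w^{1/(Q-1)},\qquad\lambda_k(t)=\frac1k+\max_{s\in\T}\big(\lambda(s)-k|t-s|\big).\]
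The functions $\lambda_k$ are $k$-Lipschitz, take values in $(0,2]$ and decrease to $\lambda$. Define
\[Y(t,\omega)=\sum_{k\geq1}\tau^k\lambda_k(t)\,\omega_k\in\R^D,\qquad\gamma_\omega(t)=(e^{it},Y(t,\omega)).\]
The curves $\gamma_\omega$ are uniformly Lipschitz. If $\omega$ and $\omega'$ first differ in position $k$ then, because $\tau<1/2$,
\begin{equation}\label{eq:cantor}
|Y(t,\omega)-Y(t,\omega')|\approx\tau^k\lambda_k(t).
\end{equation}
So $(t,\omega)\mapsto\gamma_\omega(t)$ is a homeomorphism of $\T\times\Sigma$ onto a compact set $Z$. Let $m$ be the image of $\Le^1\otimes\nu$ under this map.

\begin{lemma}\label{lem:measure}
We have $\Ha^Q|_Z\approx w(t)\,m$.
\end{lemma}

\begin{proof}
The set $Z\cap B(\gamma_\omega(t),r)$ lies between the images of two sets of the form
\[\{t'\colon|t'-t|<cr\}\times\{\omega'\colon|Y(t,\omega')-Y(t,\omega)|<cr\}\]
with $c\approx1$. Let $k(r)$ be the first $k$ with $\tau^k\lambda_k(t)\leq r$. The sequences agreeing with $\omega$ in the first $k$ positions have measure $2^{-Dk}=\tau^{k(Q-1)}$. By \eqref{eq:cantor}, for small $r$ the number $m(B(\gamma_\omega(t),r))$ therefore lies between constant multiples of $r\tau^{k(cr)(Q-1)}$, for two constants $c\approx1$.

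As $r\to0$ we have $k(r)\to\infty$. If $\lambda(t)>0$ then $\tau^{k(r)}/r\approx1/\lambda(t)$ for small $r$. If $\lambda(t)=0$ then $\tau^{k(r)}/r\to\infty$. Thus the upper $Q$-density of $m$ at $\gamma_\omega(t)$ is comparable to $1/w(t)$, and is infinite if $w(t)=0$. The lemma follows by applying the density theorem \cite[Theorem 6.9]{Mat95} on the sets $\{2^{-i-1}<w\leq2^{-i}\}$ and $\{w=0\}$.
\end{proof}

We now build the manifold. For each non empty finite word $\sigma$ in the alphabet choose a closed ball $B_\sigma$ in $S^{n-1}\subset\R^n$. We require that balls of words of equal length are disjoint, that $B_{\sigma'}$ lies in the interior of $\frac12B_\sigma$ when $\sigma'$ properly extends $\sigma$, and that the radii tend to zero with the length $|\sigma|$. We identify the Cantor set $\bigcap_k\bigcup_{|\sigma|=k}B_\sigma$ with $\Sigma$. Let $\chi_\sigma\colon S^{n-1}\to[0,1]$ be smooth, supported in $B_\sigma$ and equal to $1$ on $\frac12B_\sigma$. For $y\in S^{n-1}$ put
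\[Y(t,y)=\sum_{k\geq1}\tau^k\lambda_k(t)\sum_{|\sigma|=k}\chi_\sigma(y)\,\sigma_k,\qquad h(y)=\sum_{k\geq1}2^{-k}\Big(1-\sum_{|\sigma|=k}\chi_\sigma(y)\Big).\]
These maps are continuous, $Y$ extends the map defined above, and $h\geq0$ vanishes exactly on $\Sigma$. Near a point outside $\Sigma$ only finitely many $\chi_\sigma$ are non zero, and at each point at most one has non zero gradient. Hence
\[G(t,y)=(e^{it},Y(t,y),h(y))\]
is locally Lipschitz on $\T\times(S^{n-1}\setminus\Sigma)$, and its differential has rank at most $2$ almost everywhere there.

Let $(\eta_i)$ be a locally finite smooth partition of unity on $S^{n-1}\setminus\Sigma$ with compact supports. Put $\theta=\sum_i\varepsilon_i\eta_i$, where $0<\varepsilon_i\leq2^{-i}$. This is a continuous function on $S^{n-1}$ which vanishes exactly on $\Sigma$. The map
\[\Xi(t,y)=(G(t,y),\theta(y)y)\]
is continuous. It is injective, since the last entry determines $y$ when $y\notin\Sigma$ and \eqref{eq:cantor} applies when $y\in\Sigma$. Its image $X$ is therefore homeomorphic to $S^1\times S^{n-1}$. We regard $t$ and $h$ as functions on $X$, and identify $Z$ with $\{h=0\}\subset X$.

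\begin{lemma}\label{lem:thin}
Given numbers $\delta_j>0$, the $\varepsilon_i$ can be chosen so that $\Ha^Q(X)<\infty$ and $\Ha^Q(\{0<h<j^{-1/2}\})\leq\delta_j$ for all $j$.
\end{lemma}

\begin{proof}
If $n<Q$ then $\Ha^Q(X\setminus Z)=0$. Suppose $n=Q\geq3$ and take the $\varepsilon_i$ so small that $\theta+|\nabla\theta|\leq1$ outside $\Sigma$. All $n\times n$ minors of $DG$ vanish, so every non zero $n\times n$ minor of $D\Xi$ contains a row of the differential of $\theta(y)y$. Thus the Jacobian of $\Xi$ is at most $b(y)(\theta+|\nabla\theta|)$, for a locally bounded Borel function $b$ on $S^{n-1}\setminus\Sigma$ which does not depend on the $\varepsilon_i$.

By the area formula, there are constants $c_i$ such that $\Ha^n(X\setminus Z)\leq\sum_ic_i\varepsilon_i$. The same bound holds for the measure of $\{0<h<j^{-1/2}\}$, with the sum restricted to those $i$ for which the support of $\eta_i$ meets $\{h<j^{-1/2}\}$. Each $i$ occurs for only finitely many $j$. We choose $\varepsilon_i$ so that $c_i\varepsilon_i\leq2^{-i}$, and $c_i\varepsilon_i\leq2^{-i}\delta_j$ for each of these $j$.
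\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Apply Lemma \ref{lem:thin} with $\delta_j=(2^j\sup g_j)^{-(1+\alpha)}$. Let $f=\cos t$, which is the first coordinate on $X$. By Lemmas \ref{lem:weight} and \ref{lem:measure}, $\Ha^Q(Z)>0$.

Let $p=1+\alpha$ and $\rho_j=g_j(t)\chi_{\{h<j^{-1/2}\}}$. By the three lemmas of this section, $\|\rho_j\|_{L^p}\leq C2^{-j}$, so $\rho=\sum_j\rho_j\in L^p(X)$. Let $\gamma$ be a curve in $X$ parametrized by arc length. Then $t\circ\gamma$ and $h\circ\gamma$ are $1$-Lipschitz. Suppose that $\gamma(s)\in Z$ and $|(t\circ\gamma)'(s)|=c>0$ at an interior point $s$. For all large $j$, on the interval $[s,s+2/(cj)]$ the curve stays in $\{h<j^{-1/2}\}$ and $t\circ\gamma$ covers an arc of length $1/j$. Hence $\int_\gamma\rho_j\geq1$ for all large $j$, and $\int_\gamma\rho=\infty$.

Consequently $(f\circ\gamma)'=0$ almost everywhere on $\gamma^{-1}(Z)$ for $p$-a.e.\ curve. So $\chi_{X\setminus Z}$ is a $p$-upper gradient of $f$. This proves the first assertion for $p=1+\alpha$, and therefore for all smaller $p$.

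Now let $1+\alpha<p<\infty$ and let $\rho\in L^p(X)$ be a non negative Borel function. By H\"older's inequality and Lemmas \ref{lem:weight} and \ref{lem:measure},
\[\int_\Sigma\int_{\gamma_\omega}\rho\dd\nu(\omega)\leq C\int_Z\rho\dd m\leq C\|\rho\|_{L^p}\Big(\int_\T w^{1/(1-p)}\Big)^{1-1/p}<\infty.\]
Hence any $p$-upper gradient $g$ of $f$ satisfies \eqref{eq:ac} on $\gamma_\omega$ for $\nu$-almost every $\omega$. It follows that $|\sin t|\leq Cg$ almost everywhere on $Z$, which proves the second assertion.
\end{proof}

\section{Linearly locally contractible manifolds}

We finish by showing that quantitative topology excludes the examples of the previous section with $n=Q$. A compact space $X$ is linearly locally contractible if there is $\lambda\geq1$ such that every ball $B(x,r)$ with $r<\operatorname{diam}X/\lambda$ is contractible in $B(x,\lambda r)$. In the Ahlfors regular case the independence of $p$ below follows from \cite{Sem96} and \cite{Che99}. Here no upper bound on the measure of balls is assumed.

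\begin{theorem}\label{thm:llc}
Let $X$ be homeomorphic to a closed, connected, oriented, smooth $n$-manifold with $n\geq2$. If $X$ is linearly locally contractible and $\Ha^n(X)<\infty$, then statement (2) of Theorem \ref{thm:main} holds in $(X,d,\Ha^n)$ with $R=X$.
\end{theorem}

\begin{proof}
By \cite[Theorem 1.1]{BMW} there is an integral $n$-current $T$ in $X$, without boundary, such that $\|T\|\leq C\Ha^n$ and $\|T\|(B(x,r))\geq cr^n$ for $r\leq\operatorname{diam}X$. Hence $\|T\|$ is comparable to $\Ha^n$. By the representation of rectifiable currents \cite[Section 4]{AK00}, almost all of $X$ is covered by countably many compact sets $E=\Psi(A)$ with the following properties. The set $A\subset\R^n$ is compact, $\Psi$ is bi-Lipschitz, and the restriction of $T$ to $E$ is the image under $\Psi$ of the current on $A$ with an almost everywhere non zero integer multiplicity. By Proposition \ref{prop:charts} it suffices to show that each such $E$ is a ruled chart.

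Extend $\Psi^{-1}$ to a Lipschitz map $\Phi\colon X\to\R^n$. Given $e\neq0$, slice $T$ by the composition of $\Phi$ with the orthogonal projection onto $e^\perp$. By \cite[Theorems 5.6 and 5.7]{AK00}, for almost every line $\ell$ parallel to $e$ the slice $T_\ell$ is an integral $1$-current supported in $\Phi^{-1}(\ell)$. Slicing commutes with restriction and with push forward. So, for almost every $\ell$, the restriction of $T_\ell$ to $E$ is the image under $\Psi$ of a current on $A\cap\ell$ with almost everywhere non zero multiplicity. Thus $\Ha^1$ on $E\cap\Phi^{-1}(\ell)$ is absolutely continuous with respect to $\|T_\ell\|$.

An integral $1$-current is a countable sum, with additive mass, of currents given by injective curves and simple closed curves \cite{BDP22}. For $T_\ell$ these curves lie in its support and carry $\|T_\ell\|$. Cutting each closed curve in two gives the curves required in Definition \ref{def:chart}.
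\end{proof}

\begin{remark}
The proof of Lemma \ref{lem:separate} only needs every continuous map $X\to S^1$ to have winding number zero on loops in $U$. Theorems \ref{thm:main} and \ref{thm:strong} therefore also hold for Peano continua whose first \v Cech cohomology group is finitely generated. Indeed, this group consists of the homotopy classes of maps to $S^1$, and finitely many such maps are all null homotopic near any given point. So, for a Peano continuum of finite area, the $p$-weak gradient can depend on $p$ only if this group is infinitely generated.
\end{remark}

\end{document}
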